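\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand\RR{\mathbb{R}}
\newcommand\PP{\mathbb{P}}
\newcommand\EE{\mathbb{E}}
\newcommand\Car{\mathbf{1}}
\newcommand\eps{\varepsilon}
\newcommand\Gap{\mathrm{Gap}}
\newcommand\cC{\mathcal{C}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cK{\mathcal{K}}
\newcommand\cN{\mathcal{N}}
\newcommand\cR{\mathcal{R}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{The}{Theorem}[section]
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Cor}[The]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[The]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[The]{Remark}

\begin{document}

\title[Sharp nonlinear large deviation bounds]{Sharp nonlinear large deviation bounds for product measures with applications to Ising models and sparse random hypergraphs}
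\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an arbitrary product measure, we determine up to constant factors the largest error of the mean-field approximation among potentials whose gradient lies in a given convex set of bounded fields. The answer is a localized width of this set, computed with the reference measure itself, and the constants depend only on the bound on the fields. Our upper estimate also allows unbounded fields. It contains Augeri's covering number and Rademacher width bounds for product measures, and it has a dimension-free large deviation counterpart. We give two applications. For the Ising model, we improve the exponent in Eldan's Schatten norm estimate. For every fixed uniform hypergraph of maximum degree $\Delta\geq 2$, we prove that the upper tail of its number of copies in the binomial random hypergraph is governed by planting in the whole range $n^{-1/\Delta}\ll p\ll 1$.
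\end{abstract}

\maketitle

\section{Introduction}

This paper is about a quantitative question. Suppose that $X$ has independent coordinates, and that all we know about a function $f$ is a convex set $W$ containing its gradient. \textit{How large an error} can we make by computing the free energy of $f$, or the tail of $f(X)$, from exponential tilts of $X$ alone?

Chatterjee and Dembo \cite{CD} discovered that on the discrete hypercube this error is small if $W$ has low metric entropy and $f$ is smooth enough. Their theory was developed by Yan \cite{Yan}, by Austin \cite{Austin}, and by Eldan \cite{E1}, who measured $W$ by its Gaussian width. In \cite{A1}, Augeri used convex duality to bound the error by a covering number of $W$ and nothing else, for every compactly supported measure. She then proved in \cite{A2} that for the uniform measure on the hypercube it is at most a constant times the Rademacher width of $W$.

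Neither of her two bounds implies the other, and both can be too large by a power of the dimension. Moreover, they depend on the law of $X$ only through its support, so they do not improve when $X$ is sparse. To our knowledge, the correct order of the error is known only for the Gaussian measure, where it follows from the work of Mourtada \cite{Mourtada} on universal coding.

We will prove an upper bound which is adapted to the law of $X$ and contains both of Augeri's estimates for product measures. When the fields in $W$ are bounded, we will show that it is attained up to a constant factor, for every product measure and every $W$. We will then apply our bounds to the Ising model and to subgraph counts in random hypergraphs. The second application relies on the adaptation to sparse measures.

\subsection{Main results}
Let $\mu=\mu_1\otimes\cdots\otimes\mu_n$ be a probability measure on $\RR^d=\RR^{d_1}\times\cdots\times\RR^{d_n}$. We write $x=(x_1,\ldots,x_n)$ for the decomposition of a vector into blocks. Let $X$ have law $\mu$, and let $K$ be the closed convex hull of the support. We assume throughout that
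$$\Lambda(\lambda)=\log\EE e^{\langle\lambda,X\rangle}=\sum_{i=1}^n\Lambda_i(\lambda_i)$$
is finite on $\RR^d$, and we denote by $\Lambda^*$ its Legendre transform. Set
$$\ell_i(\lambda,x_i)=\langle\lambda_i,x_i\rangle-\Lambda_i(\lambda_i),\qquad \ell(\lambda,x)=\sum_{i=1}^n\ell_i(\lambda,x_i).$$
The \textit{tilt} $\mu_\lambda=e^{\ell(\lambda,\cdot)}\mu$ is a product probability measure with mean $\nabla\Lambda(\lambda)$.

For a nonempty compact set $V$, let $h_V(x)=\max_{\lambda\in V}\langle\lambda,x\rangle$. The letter $W$ will always denote a nonempty compact convex subset of $\RR^d$. We let $\cF(W)$ be the class of functions $f:K\to\RR$ such that
$$\forall x,y\in K,\quad f(x)-f(y)\leq h_W(x-y).$$
It contains every $C^1$ function with $\nabla f(K)\subset W$. Our object of study is
$$\cG(W)=\sup_{f\in\cF(W)}\Gap(f),\qquad \Gap(f)=\log\int e^fd\mu-\sup_{y\in K}\{f(y)-\Lambda^*(y)\}.$$
In this notation, \cite[Theorem 1.1]{A1} says that if $K$ has diameter $D$ and $\mathcal D_\delta$ is a $\delta/D$-net of $W$, then
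\begin{equation}\label{old1}
\cG(W)\leq\log|\mathcal D_\delta|+\delta.
\end{equation}
The result of \cite{A2} is that for the uniform measure on $\{-1,1\}^n$,
\begin{equation}\label{old2}
\cG(W)\leq\kappa\, b(W),
\end{equation}
where $\kappa$ is universal and $b(W)=\EE h_W(\eps)$ for a vector $\eps$ of independent uniform signs.

We will measure $W$ as follows. For a centered random vector $\eta$, the \textit{localized width} of $W$ is
$$\cC(W,\eta)=\inf\Big\{\log N+\max_{j\leq N}\EE h_{W_j}(\eta)\ :\ W=W_1\cup\cdots\cup W_N\Big\},$$
where the $W_j$ are nonempty and compact. It remains to say which $\eta$ may be used. Write $Y\preceq Y'$ if $\EE\varphi(Y)\leq\EE\varphi(Y')$ for every convex Lipschitz function $\varphi$. If $Y$ and $Y'$ have independent blocks and $Y_i\preceq Y_i'$ for all $i$, then $Y\preceq Y'$, as one sees by exchanging one block at a time.

\begin{Def}\label{dom}
A centered random vector $\eta$ with independent blocks \textit{dominates} a set $V\subset\RR^d$ if, for every $i$, we have $\zeta-\EE\zeta\preceq\eta_i$ for all integrable $\zeta$ whose law has a density with respect to $\mu_i$ bounded by $\sup_{\lambda\in V}e^{\ell_i(\lambda,\cdot)}$.
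\end{Def}

Such a vector also dominates every subset of $V$. All our examples come from two couplings.

\begin{Lem}\label{couplings}
Let $\zeta$ be an integrable random vector with law $\nu$.
\begin{enumerate}
\item[(i)] If $Z$ is integrable with law $\rho$, and $\nu\leq c\rho$ for some $c\geq1$, then $\zeta-\EE\zeta\preceq c(Z-\EE Z)$.
\item[(ii)] If $\zeta$ takes values in an interval of length $D$, then $\zeta-\EE\zeta\preceq DU$, where $U$ is uniform on $[-1,1]$.
\end{enumerate}
\end{Lem}
\begin{proof}
(i) Given $\zeta$, draw $Z$ from $\rho+c^{-1}(\delta_\zeta-\nu)$, which is a probability measure because $\nu\leq c\rho$. Then $Z$ has law $\rho$, and $\EE[c(Z-\EE Z)\mid\zeta]=\zeta-\EE\zeta$. Jensen's inequality gives the claim.

(ii) We may take the interval to be $[0,1]$. By convexity we may then replace $\zeta$ with a Bernoulli variable of the same mean $y$. If we realize it as $\zeta=\Car_{U>1-2y}$, then $\EE[U\mid\zeta]=\zeta-y$, and we conclude in the same way.
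\end{proof}

Our first theorem is the upper bound.

\begin{The}\label{main}
If $\eta$ dominates $W$, then $\cG(W)\leq\cC(W,\eta)$. In particular, the following hold.
\begin{enumerate}
\item[(i)] Let $\rho=\rho_1\otimes\cdots\otimes\rho_n$ be a probability measure with finite mean and $c\geq 1$ be such that $\big(\sup_{\lambda\in W}e^{\ell_i(\lambda,\cdot)}\big)\mu_i\leq c\rho_i$ for all $i$. If $Z$ has law $\rho$, then
$$\cG(W)\leq\cC\big(W,c(Z-\EE Z)\big).$$
\item[(ii)] Suppose that each $\mu_i$ is supported on a real interval of length $D_i$. If $U_1,\ldots,U_n$ are independent and uniform on $[-1,1]$, then
$$\cG(W)\leq\cC\big(W,(D_iU_i)_{i\leq n}\big).$$
\end{enumerate}
\end{The}

Part (ii) contains both earlier bounds. A set inside a ball of radius $\delta/D$ has width at most $\delta/\sqrt3$, because we can take $\sum_iD_i^2=D^2$. This gives \eqref{old1} for these measures. Taking $N=1$ and using $U_i\preceq\eps_i$ gives \eqref{old2} with $\kappa=2$, now for every product measure on $[-1,1]^n$.

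We say that $W$ has \textit{oscillation at most $L$} if $|\langle\lambda_i,x-x'\rangle|\leq L$ for all $\lambda\in W$, all $i$, and all $x,x'$ in the support of $\mu_i$. For spin systems this means that the local fields are bounded. Under this condition we can answer the opening question.

\begin{The}\label{sharp}
If $W$ has oscillation at most $L$, then
$$\frac{e^{-3L}}{19}\,\cC(W,X-\EE X)\ \leq\ \cG(W)\ \leq\ e^{L}\,\cC(W,X-\EE X).$$
For each $L>0$, the factor $e^L$ on the right is the best possible.
\end{The}

There is no additive error, and the constants do not depend on the dimension, on $W$, or on $\mu$. The lower bound concerns the worst $f$ in $\cF(W)$, and a particular $f$ may do better. Its constant has to depend on $L$: for a single fair coin and $W=[0,L]$, we have $\cG(W)\leq\log2$ by Lemma \ref{reduction} below, while $\cC(W,X-\EE X)$ is unbounded in $L$.

\begin{Rem}
Let $\mu$ be uniform on $\{-1,1\}^n$ and $W=\{t(1,\ldots,1)+\lambda:|t|\leq1,\ \|\lambda\|_1\leq1\}$. Cutting the range of $t$ into intervals of length $n^{-1/2}$ gives $\cG(W)=O(\log n)$. The right side of \eqref{old2} has order $\sqrt n$. That of \eqref{old1} has order at least $n^{1/3}$, because the $\ell^1$ ball has entropy of order at least $n^{1/3}$ at scale $n^{-1/6}$.

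Next, let $\mu$ be the Bernoulli product measure of parameter $p$ and $W=[0,1]^n$. Then Theorem \ref{sharp} gives $\cG(W)\leq e\,np$, whereas $b(W)$ and the right side of \eqref{old1} have order at least $n$ for all $p$.
\end{Rem}

Localization is also useful without independence, that is, with a single block. Let $g(W)=\EE h_W(\Gamma)$, where $\Gamma$ is a standard Gaussian vector.

\begin{Pro}\label{general}
Let $\mu$ be any probability measure on $\RR^d$ such that $\nabla^2\Lambda\leq\sigma^2\mathrm{Id}$ everywhere. Then $\cG(W)\leq\kappa\,\sigma g(W)$, where $\kappa$ is universal.
\end{Pro}

For a support of diameter $\sqrt d$, \cite[Corollary 1.2]{A1} gives $O(d^{1/3}g(W)^{2/3})$. If $\sigma=O(1)$, Proposition \ref{general} is of smaller order whenever that bound is $o(d)$.

We turn to large deviations. It will be convenient to allow a restriction on the tilts. For a closed convex set $B$ containing $0$, put
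$$\Lambda_B^*(y)=\sup_{\lambda\in B}\ell(\lambda,y).$$
For $A\subset\RR^d$, let $A_\delta$ be the set of $y\in\RR^d$ such that $h_W(x-y)\leq\delta$ for some $x\in A$.

\begin{The}\label{NL}
Suppose that $\eta$ dominates $B$. Let $W=W_1\cup\cdots\cup W_N$ with $W_j$ nonempty and compact, and set
$$w=\max_j\EE h_{W_j}(\eta),\qquad w_+=\max_j\EE\big[h_{W_j}(\eta)_+\big].$$
Then for every Borel set $A$ and every $\delta>w$,
$$\mu(A)\leq eN\Big(1+\frac{w_+}{\delta-w}\Big)\exp\Big(-\inf_{A_\delta}\Lambda_B^*\Big).$$
\end{The}

\begin{Cor}\label{tail}
In the setting of Theorem \ref{main}(ii), let $\eta=(D_iU_i)_{i\leq n}$ and $f\in\cF(W)$. Define $\phi(t)=\inf\{\Lambda^*(y):y\in K,\ f(y)\geq t\}$. If $\delta>0$ and $\delta\geq2\EE[h_W(\eta)_+]$, then
$$\forall t\in\RR,\quad\PP(f(X)\geq t)\leq 2e\cdot e^{-\phi(t-\delta)}.$$
\end{Cor}
\begin{proof}
By Lemma \ref{couplings}(ii), $\eta$ dominates $B=\RR^n$. Apply Theorem \ref{NL} with $N=1$ and $A=\{x\in K:f(x)\geq t\}$. A point of $A_\delta$ at which $\Lambda^*$ is finite belongs to $K$, and so satisfies $f(y)\geq t-\delta$.
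\end{proof}

The tail bound of \cite{A2}, which is for Bernoulli measures, has an additive error in the exponent that is logarithmic in the dimension. That of \cite[Corollary 1.8]{A1} involves the size of a net, and corresponds to taking the $W_j$ inside small balls. Both require $\phi$ to be strictly increasing in a suitable sense, which is not needed here.

\begin{Rem}[Origin of the methods]
The reduction of both problems to the supremum of the process $\ell(\lambda,X)$ is due to Augeri \cite{A1}, and a coupling with uniform variables appears in \cite{A2}. The exponential moment of this supremum is the Shtarkov sum of universal coding \cite{Sht}. Theorem \ref{sharp} is modeled on Mourtada's Gaussian theorem \cite{Mourtada}, and its lower bound likewise combines a packing estimate with a local width.

Replacing the coordinates by noise one at a time is the relaxation method of online learning \cite{CS,RSS}. That method already gives Rademacher bounds for convex Lipschitz losses, and a version of Theorem \ref{main}(ii) with signs in place of the $U_i$ could be derived from it. Variables with bounded conditional densities are compared with independent samples in smoothed analysis \cite{HRS,BHS}, using many samples per step. Our additional ingredients are the observation that the relevant one-block Gibbs measures lie below the envelope of the tilts, and the exact comparison with a single sample in Lemma \ref{couplings}(i). Together they make the estimates uniform in $\mu$.
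\end{Rem}

\subsection{Applications}

\subsubsection{Free energy of the Ising model}
The mean-field approximation for quadratic potentials was studied in \cite{BM,JKR}. Let $\|J\|_s$ denote the $\ell^s$ norm of the eigenvalues of a symmetric matrix $J$. Eldan \cite{E2} bounded the error by $O(\frac{1+s}{s}(n\|J\|_s)^{s/(s+1)})$, and Augeri \cite{A2} bounded it by $O(\sqrt n\|J\|_2)$. She observed that for $s<2$ these estimates do not seem to be comparable. The next proposition covers both.

\begin{Pro}\label{Ising}
Let $\mu$ be a product measure on $[-1,1]^n$, let $J$ be symmetric with zero diagonal, and let $f(x)=\frac12\langle x,Jx\rangle$. For every $0<s\leq2$,
$$0\leq\Gap(f)\leq\frac8s\big(\sqrt n\|J\|_s\big)^{\frac{2s}{s+2}}.$$
\end{Pro}

If $\|J\|_s=\alpha n^{1/s}$ with $\alpha\leq1$, the error has order $n\alpha^{2s/(s+2)}$, against $n\alpha^{s/(s+1)}$ in \cite{E2}. The exponent is thus larger for every $s$. An external field can be absorbed in $\mu$.

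\begin{proof}
Since the diagonal vanishes, $\int fd\mu_\lambda=f(\nabla\Lambda(\lambda))$. The lower bound then follows from \eqref{jensen} below.

For the upper bound, assume $J\neq 0$ and let $W$ be the image under $J$ of the Euclidean ball of radius $\sqrt n$. It is an ellipsoid whose semi-axes $a_i$ satisfy $\|a\|_s=\sqrt n\|J\|_s$, and $f\in\cF(W)$. Fix $\rho>0$ and put $Q=\sum_i(a_i/\rho)^s$. Let $P$ be the projection on the axes with $a_i>\rho$. The ellipsoid $PW$ contains the ball of radius $\rho$ in the range of $P$. Comparing volumes, it has a $\rho$-net $u_1,\ldots,u_N$ with
$$\log N\leq\sum_{a_i>\rho}\log(3a_i/\rho)\leq 4Q/s.$$
Let $W_j=\{\lambda\in W:|P\lambda-u_j|\leq\rho\}$. The vector $\eta=(2U_i)_{i\leq n}$ has covariance $\frac43\mathrm{Id}$, so the Cauchy--Schwarz inequality gives
$$\EE h_{W_j}(\eta)\leq\sqrt{\tfrac43}\Big[\Big(\sum_{a_i>\rho}\rho^2\Big)^{\frac12}+\Big(\sum_{a_i\leq\rho}a_i^2\Big)^{\frac12}\Big]\leq2\rho\sqrt Q.$$
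Choose $\rho=\|a\|_s^{s/(s+2)}$, so that $Q=\rho^2$. Theorem \ref{main}(ii) yields $\Gap(f)\leq(4/s+2)\rho^2\leq 8\rho^2/s$.
\end{proof}

\subsubsection{Upper tail of subgraph counts in sparse random hypergraphs}
Fix $r\geq2$ and an $r$-uniform hypergraph $H$ on $[v]=\{1,\ldots,v\}$, with $m$ edges and maximum degree $\Delta\geq2$. We identify hypergraphs with their edge sets and with the indicators of these sets. Let $\cK_n$ be the set of $r$-element subsets of $[n]$, and let $X=(X_I)_{I\in\cK_n}$ have independent Bernoulli coordinates of parameter $p=p_n$. Define
$$N_H(z)=\sum_{\substack{\phi:[v]\to[n]\\ \text{injective}}}\ \prod_{a\in H}z_{\phi(a)},\qquad\overline N=\EE N_H(X).$$
Thus $N_H(X)$ is the number of labeled copies of $H$ in $X$. For $G\subset\cK_n$, let $z^G$ equal $1$ on $G$ and $p$ elsewhere, so that $N_H(z^G)=\EE[N_H(X)\mid G\subset X]$. The least number of edges which must be planted to multiply the expected count by $t$ is
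$$\Psi_n(t)=\min\{|G|:N_H(z^G)\geq t\overline N\}.$$

\begin{The}\label{hyper}
Assume that $p\to0$ and $np^\Delta\to\infty$. Fix $t>1$ and $0<\eps<\min(1,t-1)$. For $n$ large enough,
$$(1-\eps)\Psi_n(t-\eps)\leq\frac{-\log\PP\big(N_H(X)\geq t\overline N\big)}{\log(1/p)}\leq(1+\eps)\Psi_n(t+\eps).$$
\end{The}

Since $\Lambda^*(z^G)=|G|\log(1/p)$, the first inequality implies the mean-field upper bound on the probability.

For cycles, Augeri \cite{A1} obtained the mean-field bound when $np^2\gg\log^4n$. For connected graphs, Theorem \ref{hyper} is known by the work of Harel, Mousset and Samotij \cite{HMS}, Basak and Basu \cite{BB}, and Basak and Karmakar \cite{BK}. Cohen Antonir, Harel, Mousset and Samotij \cite{CHMS} showed that the planting formula can fail polynomially below $n^{-1/\Delta}$. The exponent $1/\Delta$ therefore cannot be improved in a statement about all $H$.

For $r\geq3$, the best general result that we know is due to Cook, Dembo and Pham \cite{CDP}, who work with homomorphism counts. They prove the mean-field lower bound on the probability for $p\gg n^{-1/\Delta}$, and the upper bound for $p\gg n^{-1/\Delta'}$, where $\Delta'\in[(\Delta+1)/r,\Delta+1]$ depends on $H$. Theorem \ref{hyper} reaches smaller densities whenever $\Delta'>\Delta$. This is the case for cliques, which have $\Delta'=\Delta+1$.

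The variational problem has been solved for several families of hypergraphs \cite{LZ,CN}. For cliques we obtain the tail in the full range where Liu and Zhao solved it.

\begin{Cor}
Let $H$ be the complete $r$-uniform hypergraph on $v>r\geq3$ vertices, so that $\Delta=\binom{v-1}{r-1}$. If $n^{-1/\Delta}\ll p\ll1$ and $\theta>0$ is fixed, then
$$\lim_{n\to\infty}\frac{-\log\PP\big(N_H(X)\geq(1+\theta)\overline N\big)}{n^rp^\Delta\log(1/p)}=\min\Big\{\frac{\theta^{r/v}}{r!},\frac{\theta}{(r-1)!\,v}\Big\}.$$
\end{Cor}
\begin{proof}
By \cite[Theorem 2.3(a)]{LZ}, the infimum of $\Lambda^*(z)$ over $z\in[0,1]^{\cK_n}$ with homomorphism density at least $(1+\theta)p^m$ is asymptotic to the stated minimum times $n^rp^\Delta\log(1/p)$. This density is at least $n^{-v}N_H(z)$, and the minimum is continuous in $\theta$. We thus get the required lower bound on $\Psi_n(1+\theta)$. The matching upper bound comes from planting either a clique on $(1+o(1))\theta^{1/v}np^{\Delta/r}$ vertices, or all edges meeting a set of $(1+o(1))\theta np^\Delta/v$ vertices. Now apply Theorem \ref{hyper} and let $\eps\to0$.
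\end{proof}

\section{Upper bounds}

In this section we prove Theorems \ref{main} and \ref{NL}, and then Proposition \ref{general}. For a nonempty compact set $V$, define
$$S_V(x)=\max_{\lambda\in V}\ell(\lambda,x),\qquad\cR(V)=\log\int e^{S_V}d\mu.$$
If $V=V_1\cup\cdots\cup V_N$, then clearly
\begin{equation}\label{union}
\cR(V)\leq\log N+\max_j\cR(V_j).
\end{equation}

\subsection{The free energy}
The inequality $\cG\leq\cR$ in the next lemma is the main step in Augeri's proof of \eqref{old1}. We include a short argument.

\begin{Lem}\label{reduction}
We have $\cG(W)=\cR(W)$.
\end{Lem}
\begin{proof}
Let $f\in\cF(W)$ and $x\in K$. Let $\lambda$ maximize $\ell(\cdot,x)$ on $W$, and put $y=\nabla\Lambda(\lambda)\in K$. As $W$ is convex, optimality gives $\langle\lambda'-\lambda,x-y\rangle\leq0$ for all $\lambda'\in W$. Hence $h_W(x-y)=\langle\lambda,x-y\rangle$. Using $\Lambda^*(y)=\ell(\lambda,y)$, we find
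\begin{equation}\label{pointwise}
f(x)\leq f(y)+\langle\lambda,x-y\rangle=f(y)-\Lambda^*(y)+S_W(x).
\end{equation}
This shows that $\Gap(f)\leq\cR(W)$. Conversely, $S_W$ belongs to $\cF(W)$ and $S_W\leq\Lambda^*$, so $\Gap(S_W)\geq\cR(W)$.
\end{proof}

\begin{Rem}
Since $S_W\leq\Lambda^*$, \eqref{pointwise} shows that the supremum of $f-\Lambda^*$ can be restricted to $\nabla\Lambda(W)$. Moreover, Jensen's inequality gives
\begin{equation}\label{jensen}
\log\int e^fd\mu\geq\int fd\mu_\lambda-\Lambda^*(\nabla\Lambda(\lambda)).
\end{equation}
If $\eta$ dominates $W$ and $\lambda\in W$, then $\int fd\mu_\lambda\geq f(\nabla\Lambda(\lambda))-\EE h_W(-\eta)$. So we also have the opposite estimate $\Gap(f)\geq-\EE h_W(-\eta)$.
\end{Rem}

Both upper bounds rest on the following inequality, in which $V$ need not be convex.

\begin{Pro}\label{key}
If $V$ is nonempty and compact and $\eta$ dominates $V$, then $\cR(V)\leq\EE h_V(\eta)$.
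\end{Pro}

We first treat one block, in the presence of an arbitrary offset.

\begin{Lem}\label{onestep}
Under the same assumptions, for every $i$ and every continuous $a:V\to\RR$,
$$\log\int\exp\Big(\max_{\lambda\in V}\{a(\lambda)+\ell_i(\lambda,x)\}\Big)d\mu_i(x)\leq\EE\max_{\lambda\in V}\{a(\lambda)+\langle\lambda_i,\eta_i\rangle\}.$$
\end{Lem}
\begin{proof}
Let $F(x)$ be the maximum on the left. It is a Lipschitz function, so $M=\int e^Fd\mu_i$ is finite and $\nu=M^{-1}e^F\mu_i$ has a finite mean $y$. Each $e^{\ell_i(\lambda,\cdot)}$ is a probability density, and therefore $M\geq e^{\max a}$. It follows that
$$\frac{d\nu}{d\mu_i}\leq\max_{\lambda\in V}e^{\ell_i(\lambda,\cdot)}.$$
Thus, if $\zeta$ has law $\nu$, Definition \ref{dom} gives $\zeta-y\preceq\eta_i$.

Let $\mathcal H=\EE F(\zeta)-\log M$ be the relative entropy of $\nu$ with respect to $\mu_i$. By the Gibbs variational principle, $\ell_i(\lambda,y)\leq\mathcal H$ for every $\lambda$. Since $\ell_i(\lambda,\zeta)=\ell_i(\lambda,y)+\langle\lambda_i,\zeta-y\rangle$, we obtain
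$$\log M=\EE F(\zeta)-\mathcal H\leq\EE\max_{\lambda\in V}\{a(\lambda)+\langle\lambda_i,\zeta-y\rangle\}.$$
The last maximum is a convex Lipschitz function of $\zeta-y$. Replacing $\zeta-y$ by $\eta_i$ can only increase its expectation.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
For $0\leq k\leq n$, let
$$F_k(x_1,\ldots,x_k)=\EE\max_{\lambda\in V}\Big\{\sum_{i\leq k}\ell_i(\lambda,x_i)+\sum_{i>k}\langle\lambda_i,\eta_i\rangle\Big\}.$$
Then $F_n=S_V$ and $F_0=\EE h_V(\eta)$. We claim that for $k\geq1$,
$$\log\int e^{F_k(x_1,\ldots,x_k)}d\mu_k(x_k)\leq F_{k-1}(x_1,\ldots,x_{k-1}).$$
The functional $F\mapsto\log\int e^Fd\mu_k$ is convex. We may therefore move the expectation over $(\eta_i)_{i>k}$ outside of it, which can only increase the left side. For fixed $(\eta_i)_{i>k}$, apply Lemma \ref{onestep} to the $k$th block with
$$a(\lambda)=\sum_{i<k}\ell_i(\lambda,x_i)+\sum_{i>k}\langle\lambda_i,\eta_i\rangle.$$
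As the blocks of $\eta$ are independent, this proves the claim. Integrating $x_n,\ldots,x_1$ in turn gives $\cR(V)\leq F_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Combine Lemma \ref{reduction}, inequality \eqref{union}, and Proposition \ref{key} applied to each $W_j$. Parts (i) and (ii) then follow from the corresponding parts of Lemma \ref{couplings}.
\end{proof}

\subsection{Deviation probabilities}
As in \cite{A1}, duality turns the event $A$ into a deviation of $\ell(\lambda,X)$ along the cone generated by $W$. The slack $\delta-w$ will then make the contributions of the different scales summable.

\begin{proof}[Proof of Theorem \ref{NL}]
Note that $\delta>w\geq0$, because $\eta$ is centered. We may assume that $A$ is contained in the support of $\mu$. Put $\mathcal I=\inf_{A_\delta}\Lambda_B^*$ and $C=\{u:h_W(u)\leq\delta\}$. The set $C$ is closed and convex, and has $0$ in its interior. By the bipolar theorem, its support function is
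$$h_C(\lambda)=\delta\inf\{\theta\geq0:\lambda\in\theta W\},$$
with the convention $\inf\emptyset=+\infty$.

Fix $x\in A$. The domain of $\Lambda_B^*$ contains that of $\Lambda^*$, which is dense in $K$. Hence the interior of $x-C$ meets the relative interior of the domain of $\Lambda^*_B$. Fenchel's duality theorem \cite[Theorem 31.1]{Rock} therefore applies. The conjugate of $\Lambda^*_B$ equals $\Lambda$ on $B$ and $+\infty$ elsewhere, so we get
\begin{equation}\label{dual}
\mathcal I\leq\inf_{y\in x-C}\Lambda_B^*(y)=\sup\{\ell(\lambda,x)-\theta\delta:\theta\geq0,\ \lambda\in B\cap\theta W\}.
\end{equation}

Let $s>0$. For $j\leq N$ and integers $k\geq0$, consider the compact sets
$$V_{j,k}=B\cap\bigcup_{ks\leq\theta\leq(k+1)s}\theta W_j,$$
omitting those which are empty. They are dominated by $\eta$, and $h_{V_{j,k}}\leq ks\,h_{W_j}+s\,(h_{W_j})_+$. Proposition \ref{key} gives $\cR(V_{j,k})\leq ksw+sw_+$. On the other hand, \eqref{dual} implies that for $x\in A$,
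$$e^{\mathcal I}\leq\sum_{j,k}\exp\big(S_{V_{j,k}}(x)-ks\delta\big).$$
Integrating over $A$, we obtain
$$e^{\mathcal I}\mu(A)\leq\frac{Ne^{sw_+}}{1-e^{-s(\delta-w)}}\leq Ne^{sw_+}\Big(1+\frac1{s(\delta-w)}\Big).$$
Take $s=1/w_+$, or let $s\to\infty$ if $w_+=0$.
\end{proof}

\subsection{Measures with bounded tilted covariance}
We use two classical facts, in which $\kappa$ denotes a universal constant that may change from line to line. Sudakov's inequality says that $W$ is covered by $\exp(\kappa g(W)^2/\rho^2)$ balls of radius $\rho$ centered in $W$. The majorizing measure theorem implies that if $\EE e^{\langle u,Y\rangle}\leq e^{|u|^2/2}$ for all $u$, and if $T$ contains $0$ and lies in the centered ball of radius $\rho$, then
\begin{equation}\label{MM}
\forall t\geq0,\quad\PP\big(h_T(Y)>\kappa(g(T)+t\rho)\big)\leq2e^{-t^2}.
\end{equation}
Both can be found in \cite[Chapters 7 and 8]{Ver}.

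\begin{proof}[Proof of Proposition \ref{general}]
By scaling we may take $\sigma=1$, and we may assume that $g=g(W)>0$. Let $\rho=\min(\sqrt g,\mathrm{diam}\,W)$. Since $\mathrm{diam}\,W\leq\sqrt{2\pi}\,g$, we have $\rho+\rho^2\leq\kappa g$. Moreover, $W$ is covered by at most $e^{\kappa g}$ sets of the form $V=\{\lambda\in W:|\lambda-u|\leq\rho\}$ with $u\in W$.

Fix one of them. Let $X^u$ have law $\mu_u$ and put $Y=X^u-\nabla\Lambda(u)$. By convexity of $\Lambda$,
$$\ell(\lambda,X^u)-\ell(u,X^u)\leq\langle\lambda-u,Y\rangle,$$
so that $\cR(V)\leq\log\EE\exp h_{V-u}(Y)$. The bound on $\nabla^2\Lambda$ shows that \eqref{MM} applies to $Y$. Integrating it gives $\cR(V)\leq\kappa(g+\rho+\rho^2)\leq\kappa g$. We conclude with \eqref{union} and Lemma \ref{reduction}.
\end{proof}

\section{Optimality of the localized width}

This section contains the proof of Theorem \ref{sharp}. The oscillation bound implies that on the support of $\mu_i$,
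\begin{equation}\label{ratio}
\forall\lambda\in W,\quad e^{-L}\leq e^{\ell_i(\lambda,\cdot)}\leq e^L.
\end{equation}
Theorem \ref{main}(i) therefore applies with $\rho=\mu$ and $c=e^L$. The upper bound follows, since $\cC(W,c\eta)\leq c\,\cC(W,\eta)$ for $c\geq1$.

\subsection{The lower bound}
Define a seminorm by $\|\lambda\|^2=\mathrm{Var}\langle\lambda,X\rangle$. The Hessian $\nabla^2\Lambda(u)$ is the covariance of $\mu_u$, and it is block diagonal. Applying \eqref{ratio} in each block, together with $\mathrm{Var}\,Y=\min_t\EE(Y-t)^2$, we get
\begin{equation}\label{hess}
\forall u\in W,\ \forall \lambda\in\RR^d,\quad e^{-L}\|\lambda\|^2\leq\langle\lambda,\nabla^2\Lambda(u)\lambda\rangle\leq e^L\|\lambda\|^2.
\end{equation}
Fix any $R>\cR(W)$, and define the radius $\rho>0$ by $\rho^2=32e^LR$. We will show that at this scale both terms in the localized width are at most a multiple of $R$.

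\begin{Lem}\label{packing}
If $u_1,\ldots,u_N\in W$ and $\|u_j-u_k\|>\rho$ for $j\neq k$, then $\log N\leq2R$.
\end{Lem}
\begin{proof}
Let $g_j=e^{\ell(u_j,\cdot)}$. For $j\neq k$, the strong convexity given by \eqref{hess} shows that
$$\int\sqrt{g_jg_k}\,d\mu=\exp\Big(\Lambda\Big(\frac{u_j+u_k}2\Big)-\frac{\Lambda(u_j)+\Lambda(u_k)}2\Big)\leq e^{-e^{-L}\rho^2/8}=e^{-4R}.$$
Now $\sum_jg_j\leq e^{S_W/2}\sum_j\sqrt{g_j}$. Integrating and using the Cauchy--Schwarz inequality gives
$$N^2\leq e^R\big(N+N(N-1)e^{-4R}\big).$$
This rearranges to
$$N\leq e^R+\frac{e^R-1}{e^{3R}-1}\leq e^R+\frac13.$$
If $N\geq2$, then $e^R\geq5/3$, and so $e^R+1/3\leq e^{2R}$. If $N=1$ there is nothing to prove.
\end{proof}

\begin{Lem}\label{local}
Let $u\in W$ and $V=\{\lambda\in W:\|\lambda-u\|\leq\rho\}$. Then $\EE h_V(X-\EE X)\leq17e^{3L}R$.
\end{Lem}
\begin{proof}
Let $X^u$ have law $\mu_u$ and put $Y=X^u-\nabla\Lambda(u)$. For $\lambda\in V$, Taylor's formula and \eqref{hess} give
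$$\ell(\lambda,X^u)-\ell(u,X^u)\geq\langle\lambda-u,Y\rangle-\tfrac12e^L\rho^2.$$
By a change of measure and Jensen's inequality, and because $Y$ is centered,
$$R\geq\log\EE e^{S_V(X^u)-\ell(u,X^u)}\geq\EE h_V(Y)-16e^{2L}R.$$
By \eqref{ratio}, $\mu_i$ is at most $e^L$ times the $i$th marginal of $\mu_u$. Lemma \ref{couplings}(i), applied in each block, yields $X-\EE X\preceq e^LY$. Hence $\EE h_V(X-\EE X)\leq e^L(1+16e^{2L})R$.
\end{proof}

Take a maximal family as in Lemma \ref{packing}. The corresponding sets $V$ of Lemma \ref{local} cover $W$. Therefore
$$\cC(W,X-\EE X)\leq2R+17e^{3L}R\leq19e^{3L}R.$$
Letting $R$ decrease to $\cR(W)=\cG(W)$ proves the lower bound.

\subsection{The constant $e^L$}
Let $n=1$, let $\mu$ be the Bernoulli law of parameter $p$, and let $W=[L-s,L]$ with $0<s<L$. This set has oscillation at most $L$. Since $\mu_\lambda(\{1\})=\Lambda'(\lambda)$ is increasing, Lemma \ref{reduction} gives
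$$\cG(W)=\log\big(1+\Lambda'(L)-\Lambda'(L-s)\big).$$
On the other hand, $\cC(W,X-\EE X)\leq\EE h_W(X-p)=p(1-p)s$. Hence
$$\liminf_{s\to0}\frac{\cG(W)}{\cC(W,X-\EE X)}\geq\frac{\Lambda''(L)}{p(1-p)}=\frac{e^L}{(1-p+pe^L)^2}.$$
The right side tends to $e^L$ as $p\to0$. This completes the proof of Theorem \ref{sharp}. \qed

\section{Subgraph counts in sparse random hypergraphs}

We now prove Theorem \ref{hyper}. A moment argument first reduces the problem to the appearance of a small seed. We then apply Theorem \ref{NL}, allowing only tilts which raise the edge probabilities to at most $q=p^\gamma$, for a small fixed $\gamma$. This restriction costs a fraction of order $\gamma$ in the rate. In exchange, the width is computed with a random hypergraph of density $q\to0$, and we will see that it vanishes.

We will use Finner's inequality \cite{Finner}, as is customary in this problem. Let $g_1,\ldots,g_k$ be nonnegative functions on a finite product of probability spaces, such that at most $D$ of them depend on any given coordinate. Then
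\begin{equation}\label{finner}
\int\prod_jg_j^{1/D}\leq\prod_j\Big(\int g_j\Big)^{1/D}.
\end{equation}
Throughout, $p\to0$ and $np^\Delta\to\infty$. Note that $\overline N\sim n^vp^m$.

\subsection{Reduction to seeds}

\begin{Lem}\label{order}
For fixed $t>1$, $\Psi_n(t)$ has order $n^rp^\Delta$. In particular, $\Psi_n(t)\to\infty$.
\end{Lem}
\begin{proof}
Let $G$ consist of all edges meeting a fixed set $S$ of $\lceil tnp^\Delta\rceil$ vertices. A proportion $|S|/n$ of the injective maps send a given vertex of degree $\Delta$ into $S$. Each of them contributes at least $p^{m-\Delta}$ to $N_H(z^G)$. Hence $N_H(z^G)\geq t\overline N$, while $|G|=O(n^rp^\Delta)$.

Conversely, for any $G$ put $g=r!|G|/n^r$. Expanding $z^G\leq p+\Car_G$ and using \eqref{finner} gives
$$N_H(z^G)\leq\overline N+n^vp^m\sum_{\emptyset\neq F\subset H}(g/p^\Delta)^{|F|/\Delta}.$$
So $N_H(z^G)\geq t\overline N$ forces $g/p^\Delta$ to be bounded away from zero.
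\end{proof}

Fix $t$ and $\eps$ as in Theorem \ref{hyper}. Put $t'=t-\eps/2$, $k=\lceil C_0n^rp^\Delta\log(1/p)\rceil$ and $M=mk$, where $C_0$ is a large constant. Call $G$ a \textit{seed} if $|G|\leq M$ and $N_H(z^G)\geq t'\overline N$. Let $A$ be the set of hypergraphs containing a seed. The next lemma is the moment argument of \cite{JOR}, in the form given to it in \cite{HMS}.

\begin{Lem}\label{seed}
If $C_0$ is large enough, then $\PP(N_H(X)\geq t\overline N,\ X\notin A)\leq p^{\Psi_n(t)}$ for large $n$.
\end{Lem}
\begin{proof}
For injective maps $\phi_1,\ldots,\phi_k$, let $G_j=\phi_1(H)\cup\cdots\cup\phi_j(H)$, with $G_0=\emptyset$. If $G_k\subset X$ and $X\notin A$, then no $G_j$ is a seed. Therefore
$$\EE\big[N_H(X)^k\Car_{X\notin A}\big]\leq\sum\PP(G_k\subset X),$$
where the sum is over the sequences for which none of $G_0,\ldots,G_{k-1}$ is a seed. Since $|G_j|\leq M$, whenever $G_j$ is not a seed we have
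$$\sum_{\phi_{j+1}}\PP(G_{j+1}\subset X)=\PP(G_j\subset X)N_H(z^{G_j})\leq t'\overline N\,\PP(G_j\subset X).$$
Summing over $\phi_k,\ldots,\phi_1$ in turn bounds the moment by $(t'\overline N)^k$. By Markov's inequality the probability is at most $(t'/t)^k$, and Lemma \ref{order} finishes the proof.
\end{proof}

\subsection{The width of the gradients}
Put $\gamma=\eps/4$ and $q=p^\gamma$. Let $\xi\subset\cK_n$ contain each edge independently with probability $q$. For $|G|\leq M$, define the normalized gradient $\lambda^G\in\RR_+^{\cK_n}$ by
$$\lambda^G_I=\Car_{I\in G}\,\frac{\partial_IN_H(z^G)}{N_H(z^G)}.$$
As $N_H$ is homogeneous of degree $m$ with nonnegative coefficients, Euler's identity gives $\sum_I\lambda_I^G\leq m$.

\begin{Pro}\label{width}
We have $\EE\max_{|G|\leq M}\sum_{I\in\xi}\lambda_I^G\to0$.
\end{Pro}

We need one property of $\xi$, which concerns the Boolean test sets used in \cite{CDP}. Let $a$ be an index set of size $r$, and let $\tau=(\tau_u)_{u\in a}$ with $\tau_u\subset[n]^{a\setminus\{u\}}$. Let $Q(\tau)$ be the set of injective maps $i:a\to[n]$ whose restriction to $a\setminus\{u\}$ lies in $\tau_u$ for every $u$. Write $|\tau|=\sum_u|\tau_u|$, and let $\xi(\tau)$ be the number of $i\in Q(\tau)$ with $i(a)\in\xi$.

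\begin{Lem}\label{boxes}
Let $\beta=2(r+1)!\log n/\log(1/q)$. With probability tending to one,
\begin{equation}\label{boxbound}
\forall\tau,\quad\xi(\tau)\leq\sqrt q\,|Q(\tau)|+\beta|\tau|.
\end{equation}
\end{Lem}
\begin{proof}
Let $\theta=\frac12\log(1/q)$, which is at least $1$ for large $n$. We can write $\xi(\tau)/r!=\sum_Is_I\xi_I$, where $s_I\in[0,1]$ and $\sum_Is_I=|Q(\tau)|/r!$. Using $e^{\theta s}-1\leq se^\theta$ for $s\in[0,1]$, we get
$$\log\EE e^{\theta\xi(\tau)/r!}\leq\sqrt q\,|Q(\tau)|/r!.$$
So the inequality fails for a given $\tau$ with probability at most $e^{-\theta\beta|\tau|/r!}=n^{-(r+1)|\tau|}$. It cannot fail when $|\tau|=0$. The sum over all other $\tau$ equals $(1+n^{-r-1})^{rn^{r-1}}-1$, which tends to zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{width}]
The maximum is always at most $m$. It is thus enough to bound it by a deterministic $o(1)$ on the event \eqref{boxbound}. Fix $G$ with $|G|\leq M$, and set $g=r!M/n^r=O(p^\Delta\log(1/p))$.

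For $a\in H$ and $F\subset H\setminus\{a\}$, let $\cN(a,F)$ be the number of injective maps $\phi$ such that $\phi(a)\in G\cap\xi$ and $\phi(b)\in G$ for all $b\in F$. Expanding $z^G\leq p+\Car_G$ gives
\begin{equation}\label{expand}
\sum_{I\in G\cap\xi}\partial_IN_H(z^G)\leq\sum_{a\in H}\ \sum_{F\subset H\setminus\{a\}}p^{m-1-|F|}\cN(a,F).
\end{equation}

Fix $a$ and $F$. For a map $\psi:[v]\setminus a\to[n]$ and $u\in a$, let $\tau_u^\psi$ be the set of $j\in[n]^{a\setminus\{u\}}$ such that $(\psi,j)$ is injective on $[v]\setminus\{u\}$ and sends every edge of $F$ avoiding $u$ to an edge of $G$. Each edge of $F$ avoids some vertex of $a$. Hence $Q^\psi=Q(\tau^\psi)$ is exactly the set of $i\in[n]^a$ for which $(\psi,i)$ is injective and sends $F$ into $G$. At most $r!|G|\leq n^rg$ maps $i$ satisfy $i(a)\in G$. Combining this with \eqref{boxbound}, we obtain
\begin{equation}\label{split}
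\cN(a,F)\leq\sum_\psi\min\big(n^rg,\sqrt q\,|Q^\psi|\big)+\beta\sum_{u\in a}\sum_\psi|\tau_u^\psi|.
\end{equation}

\textbf{The first sum.} For $b\in F$, let $g_b(\psi)$ be the proportion of $i\in[n]^a$ for which $(\psi,i)$ sends $b$ onto an edge of $G$. It depends only on the restriction of $\psi$ to $b\setminus a$, and its average over $\psi$ is at most $g$. A vertex of $a$ lies in at most $\Delta-1$ edges of $F$. So \eqref{finner} on $[n]^a$ gives
$$|Q^\psi|\leq n^r\prod_{b\in F}g_b(\psi)^{1/(\Delta-1)}.$$
Using $\min(x,y)\leq x^{1/\Delta}y^{1-1/\Delta}$ and $\Delta\geq2$, we deduce that
$$\min\big(n^rg,\sqrt q\,|Q^\psi|\big)\leq n^rq^{1/4}g^{1/\Delta}\prod_{b\in F}g_b(\psi)^{1/\Delta}.$$
We sum over $\psi$ and apply \eqref{finner} again, now with $D=\Delta$. The first sum in \eqref{split} is then at most $n^vq^{1/4}g^{(|F|+1)/\Delta}$. Its contribution to \eqref{expand} is at most
$$n^vp^mq^{1/4}(g/p^\Delta)^{(|F|+1)/\Delta}=O\big(q^{1/4}\log^m(1/p)\big)\,\overline N.$$

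\textbf{The second sum.} Fix $u\in a$. The quantity $\sum_\psi|\tau_u^\psi|$ counts the injective maps on $[v]\setminus\{u\}$ which send the edges of $F$ avoiding $u$ into $G$. There are at least $|F|-\Delta+1$ such edges. Each of these maps has $n-v+1$ injective extensions to $[v]$, and each extension contributes at least $p^{m-|F|+\Delta-1}$ to $N_H(z^G)$. Therefore
$$p^{m-1-|F|}\sum_\psi|\tau_u^\psi|\leq\frac{N_H(z^G)}{(n-v+1)p^\Delta}.$$

We now divide \eqref{expand} by $N_H(z^G)\geq\overline N$. Uniformly in $G$, this gives
$$\sum_{I\in\xi}\lambda_I^G=O\Big(p^{\gamma/4}\log^m(1/p)+\frac{\beta}{np^\Delta}\Big).$$
The first term tends to zero. Since $\log n=\log(np^\Delta)+\Delta\log(1/p)$, we have $\beta=O(1+\log(np^\Delta))$, so the second term does too.
\end{proof}

\subsection{Proof of Theorem \ref{hyper}}
We start with the upper bound on the probability. Let $L=\log(q/p)=(1-\gamma)\log(1/p)$ and $B=[0,L]^{\cK_n}$. In each coordinate, a tilt from $B$ gives mass at most $pe^L=q$ to the point $1$. It gives mass at most $1\leq2(1-q)$ to the point $0$. By Lemma \ref{couplings}(i), the vector $\eta=2(\xi-q)$ dominates $B$.

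Let $W$ be the convex hull of the vectors $\lambda^G\Car_{G''}$, where $G''\subset G$ and $|G|\leq M$. Then
$$0\leq h_W(\eta)\leq2\max_{|G|\leq M}\sum_{I\in\xi}\lambda^G_I,$$
so $\EE h_W(\eta)\to0$ by Proposition \ref{width}. Take $\delta=\gamma\eps/(2t)$. For large $n$, Theorem \ref{NL} with a single cell gives
\begin{equation}\label{apply}
\PP(X\in A)\leq2e\cdot\exp\Big(-\inf_{A_\delta}\Lambda_B^*\Big).
\end{equation}

Let $y\in A_\delta$. Choose $x\in A$ with $h_W(x-y)\leq\delta$, and a seed $G\subset x$. Let $G'=\{I\in G:y_I\geq1-\gamma\}$. Testing $x-y$ against $\lambda^G\Car_{G\setminus G'}\in W$ shows that $\gamma\sum_{I\in G\setminus G'}\lambda_I^G\leq\delta$. The partial derivatives of $N_H$ are nonnegative and nondecreasing on $[0,1]^{\cK_n}$. Consequently,
$$N_H(z^{G'})\geq N_H(z^G)-\sum_{I\in G\setminus G'}\partial_IN_H(z^G)\geq\Big(1-\frac\delta\gamma\Big)t'\overline N\geq(t-\eps)\overline N.$$
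Hence $|G'|\geq\Psi_n(t-\eps)$. Taking the tilt $L\Car_{G'}\in B$ in the definition of $\Lambda_B^*$, we find that for large $n$,
$$\Lambda_B^*(y)\geq|G'|\big((1-\gamma)L-\log(1-p+q)\big)\geq(1-3\gamma)\Psi_n(t-\eps)\log(1/p).$$
Together with \eqref{apply} and Lemma \ref{seed}, this yields
$$\PP(N_H(X)\geq t\overline N)\leq(2e+1)\,p^{(1-3\gamma)\Psi_n(t-\eps)}.$$
Since $\gamma=\eps/4$ and $\Psi_n(t-\eps)\to\infty$, the first inequality of the theorem follows.

For the second inequality, let $G$ achieve $\Psi_n(t+\eps)$. Conditionally on $G\subset X$, the variable $N_H(X)$ has mean at least $(t+\eps)\overline N$, and it is at most $p^{-m}\overline N$. It therefore exceeds $t\overline N$ with conditional probability at least $\eps p^m$. Thus
$$\PP(N_H(X)\geq t\overline N)\geq\eps\,p^{m+\Psi_n(t+\eps)}.$$
As $\Psi_n(t+\eps)\to\infty$, this completes the proof. \qed

\begin{thebibliography}{99}

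\bibitem{A1} F. Augeri. Nonlinear large deviation bounds with applications to Wigner matrices and sparse Erd\H{o}s--R\'enyi graphs. \emph{Ann. Probab.} 48, 2020.

\bibitem{A2} F. Augeri. A transportation approach to the mean-field approximation. \emph{Probab. Theory Related Fields} 180, 2021. arXiv:1903.08021.

\bibitem{Austin} T. Austin. The structure of low-complexity Gibbs measures on product spaces. \emph{Ann. Probab.} 47, 2019.

\bibitem{BB} A. Basak and R. Basu. Upper tail large deviations of regular subgraph counts in Erd\H{o}s--R\'enyi graphs in the full localized regime. \emph{Comm. Pure Appl. Math.} 76, 2023.

\bibitem{BK} A. Basak and S. Karmakar. Upper tail bounds for irregular graphs. Preprint, 2025.

\bibitem{BM} A. Basak and S. Mukherjee. Universality of the mean-field for the Potts model. \emph{Probab. Theory Related Fields} 168, 2017.

\bibitem{BHS} A. Bhatt, N. Haghtalab and A. Shetty. Smoothed analysis of sequential probability assignment. arXiv:2303.04845.

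\bibitem{CS} N. Cesa-Bianchi and O. Shamir. Efficient transductive online learning via randomized rounding. arXiv:1106.2429.

\bibitem{CD} S. Chatterjee and A. Dembo. Nonlinear large deviations. \emph{Adv. Math.} 299, 2016.

\bibitem{CHMS} A. Cohen Antonir, M. Harel, F. Mousset and W. Samotij. Upper tails for irregular graphs beyond the mean-field regime. arXiv:2606.14564.

\bibitem{CDP} N. A. Cook, A. Dembo and H. T. Pham. Regularity method and large deviation principles for the Erd\H{o}s--R\'enyi hypergraph. \emph{Duke Math. J.} 173, 2024. arXiv:2102.09100.

\bibitem{CN} N. A. Cook and N. Nguyen. Upper tails for homomorphism counts in sparse random hypergraphs. arXiv:2509.26569.

\bibitem{E1} R. Eldan. Gaussian-width gradient complexity, reverse log-Sobolev inequalities and nonlinear large deviations. \emph{Geom. Funct. Anal.} 28, 2018.

\bibitem{E2} R. Eldan. Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation. \emph{Probab. Theory Related Fields} 176, 2020.

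\bibitem{Finner} H. Finner. A generalization of H\"older's inequality and some probability inequalities. \emph{Ann. Probab.} 20, 1992.

\bibitem{HRS} N. Haghtalab, T. Roughgarden and A. Shetty. Smoothed analysis with adaptive adversaries. In \emph{Proceedings of FOCS}, 2021.

\bibitem{HMS} M. Harel, F. Mousset and W. Samotij. Upper tails via high moments and entropic stability. \emph{Duke Math. J.} 171, 2022.

\bibitem{JKR} V. Jain, F. Koehler and A. Risteski. Mean-field approximation, convex hierarchies, and the optimality of correlation rounding: a unified perspective. arXiv:1808.07226.

\bibitem{JOR} S. Janson, K. Oleszkiewicz and A. Ruci\'nski. Upper tails for subgraph counts in random graphs. \emph{Israel J. Math.} 142, 2004.

\bibitem{LZ} Y. P. Liu and Y. Zhao. On the upper tail problem for random hypergraphs. arXiv:1910.02916.

\bibitem{Mourtada} J. Mourtada. Universal coding, intrinsic volumes, and metric complexity. arXiv:2303.07279.

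\bibitem{RSS} A. Rakhlin, O. Shamir and K. Sridharan. Relax and localize: from value to algorithms. arXiv:1204.0870.

\bibitem{Rock} R. T. Rockafellar. \emph{Convex Analysis}. Princeton University Press, 1970.

\bibitem{Sht} Yu. M. Shtarkov. Universal sequential coding of single messages. \emph{Probl. Inf. Transm.} 23, 1987.

\bibitem{Ver} R. Vershynin. \emph{High-Dimensional Probability}. Cambridge University Press, 2018.

\bibitem{Yan} J. Yan. Nonlinear large deviations: beyond the hypercube. \emph{Ann. Appl. Probab.} 30, 2020.

\end{thebibliography}

\end{document}
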